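\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\p}{\partial}
\newcommand{\w}{\wedge}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\SU}{\operatorname{SU}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[The unimodular isoperimetric problem]
      {The isoperimetric problem for real hypersurfaces\\
       in\\
       unimodular complex manifolds}
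\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A holomorphic volume form on a strictly pseudoconvex domain
induces a canonical measure on the boundary. The round sphere is a
saddle point of the resulting isoperimetric ratio, and Donaldson and
Lehmann conjectured that it is characterized by a minimax property.

A sharp isoperimetric inequality is proved for every smoothly bounded,
strictly pseudoconvex domain in~$\bbC^N$, the form being the
Bergman kernel with one variable fixed. Equality characterizes the ball.

On the ball, the opposite inequality is proved for every holomorphic
form. More generally, the Hardy--Littlewood embeddings of Hardy spaces
into weighted Bergman spaces are shown to be contractive in every
dimension.

The minimax characterization follows in all dimensions when the
forms are allowed to have zeros. When only forms induced by embeddings
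into~$\bbC^N$ are allowed, the minimax value is still that of the
sphere, and for $N\ge3$ no other simply-connected class attains it.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

This article establishes a sharp isoperimetric inequality for the
canonical volume of a strictly pseudoconvex real hypersurface and uses
it to single out the round sphere by a minimax property. The results
are described here in the order in which they appear.

Let $\Omega\subset\bbC^N$, $N\ge2$, be a bounded domain with smooth,
strictly pseudoconvex boundary~$M$. A holomorphic volume form
$\Upsilon=h\,\d z^1\w\cdots\w\d z^N$ gives $\Omega$ a volume~$V$.
It also induces a canonical contact form on~$M$, as in
Bryant~\cite{Bryant}, and hence gives $M$ a volume~$A$. The first
variation of~$A$ is Bryant's `mean curvature'~$a$, and the underlying
measure is that of Fefferman~\cite{Fef79}.
Section~\ref{sec: ratio} recalls the formulae
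\be\label{eq: AVR}
A=\int_M|h|^{\frac{2N}{N+1}}\,\d\nu,\qquad
V=\int_\Omega|h|^2\,\d v,\qquad
R(\Omega,h)=\frac{A}{V^{N/(N+1)}}\,,
\ee
normalized so that $A=V=1$ for the unit ball~$B$ with $h=1$.

The ratio $R$ is the complex counterpart of the ratio in Blaschke's
affine isoperimetric inequality. Its variational theory has been
studied by Hammond~\cite{Hammond}, Barrett and Hammond~\cite{BH}, and
Donaldson and Lehmann~\cite{DL}. The obvious analog $R\le1$ of
Blaschke's inequality is false, because the sphere is a saddle point.
Donaldson and Lehmann proved $R(\Omega,1)\le1$ for circular deformations of the
ball and made two conjectures. The first is that $h=1$
\emph{minimizes} $R(B,h)$. The second is that minimizing $R$ over each
biholomorphism class of hypersurfaces, and then maximizing over the
classes, characterizes the sphere.

In Section~\ref{sec: isop}, it is shown that the analog of Blaschke's
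inequality is true once the form is chosen correctly. If $K$ is the
Bergman kernel of~$\Omega$, then
\be\label{eq: intro1}
R\bigl(\Omega,K(\cdot,x)\bigr)\le1
\qquad\text{for every }x\in\Omega,
\ee
and equality at a single point~$x$ forces $\Omega$ to be biholomorphic
to the ball (Theorem~\ref{thm: isop}). No assumption of symmetry,
convexity or topology is made. The proof combines the use of
H\"older's inequality in~\cite{DL} with the pluricomplex Green function
and the monotonicity behind the sharp Ohsawa--Takegoshi
theorem~\cite{BL}. Most of the work lies in the case of equality.

In Section~\ref{sec: ball}, the first conjecture is proved:
\be\label{eq: intro2}
R(B,h)\ge1\qquad\text{for every holomorphic }h\not\equiv0.
\ee
This is the $N$-dimensional form of Carleman's
inequality~\cite{Carleman}. It is one case of
Theorem~\ref{thm: HL}, which says that all of the M\"obius-invariant
embeddings of Hardy spaces of the ball into weighted Bergman spaces
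have norm one. For $N=1$ that is a theorem of Kulikov~\cite{Kulikov}.
For $N\ge2$, Li and Su~\cite{LiSu} obtained such inequalities
conditionally, by way of an isoperimetric inequality in complex
hyperbolic space. The proof here is unconditional.

Section~\ref{sec: minimax} treats the second conjecture.
By \eqref{eq: intro1} and~\eqref{eq: intro2},
\be
\max_\Omega\ \inf_h\ R(\Omega,h)=1,
\ee
and the maximum is attained only by the ball, up to biholomorphism
(Theorem~\ref{thm: minimax}). Here $h$ may have zeros, as the Bergman
kernel sometimes does. The formulation in~\cite{DL} is narrower:
$h$ must be the Jacobian of an embedding into~$\bbC^N$.
Theorem~\ref{thm: embeddings} shows that the minimax value is still~$1$
in that formulation and that, for $N\ge3$, only the ball attains it
among domains with simply-connected boundary. Uniqueness in the
narrower formulation is \emph{not} proved when $N=2$, or when $M$ is
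CR-flat and not simply-connected.

Section~\ref{sec: generalizations} deduces from Theorem~\ref{thm: HL}
the Wehrl entropy inequality for the scalar holomorphic discrete series
of~$\SU(N,1)$, and lists what is left open.

\setcounter{tocdepth}{2}
\tableofcontents

\section{The isoperimetric ratio}\label{sec: ratio}

Except in Sections~\ref{sec: ball} and~\ref{sec: generalizations},
$N=n{+}1\ge2$. The letter $\Omega$ denotes a bounded domain in~$\bbC^N$ with
smooth, strictly pseudoconvex boundary~$M$. Set
$\d^c=\iC(\bar\p-\p)$. Let $v$ be Lebesgue measure, scaled so that
$v(B)=1$, and let $\sigma$ be the rotation-invariant probability
measure on $S=\p B$.

\subsection{The canonical measure}
A defining function~$\rho$, negative on~$\Omega$, determines two
positive measures $\kappa_\rho$ and $\tau_\rho$ on~$M$:
\be\label{eq: kappatau}
\kappa_\rho=(2\pi)^{-N}\,\d^c\rho\w(\d\d^c\rho)^n,
\qquad
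\int_Mf\,\d\tau_\rho
=\lim_{t\to0^-}\frac1{2N|t|}\int_{\{t\le\rho<0\}}f\,\d v
\ee
for continuous~$f$. On the unit sphere, with $\rho=\log|z|$, both are
equal to~$\sigma$. For a positive function~$\lambda$,
\be\label{eq: scaling}
\kappa_{\lambda\rho}=\lambda^N\kappa_\rho
\qquad\text{and}\qquad
\tau_{\lambda\rho}=\lambda^{-1}\tau_\rho\,.
\ee
Hence the measure
\be\label{eq: nu}
\nu=\kappa_\rho^{1/(N+1)}\,\tau_\rho^{N/(N+1)}
\ee
does not depend on~$\rho$; compare~\cite[\S1]{DL}.
The rules~\eqref{eq: scaling} also define $\kappa_\rho$ and $\tau_\rho$
for a defining function that is only~$C^1$, and the limit formula
in~\eqref{eq: kappatau} remains valid.

\begin{remark}[Relation with the canonical coframing]
Suppose that $h$ has no zeros. The canonical coframings
of~\cite{Bryant} satisfy $M^*\Upsilon=\theta\w\eta_1\w\cdots\w\eta_n$
and $\d\theta=\iC\sum\eta_j\w\overline{\eta_j}$. Choose $\rho$ with
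$\theta=M^*\d^c\rho$. Along~$M$ one then has
$\Upsilon=(\d^c\rho-\iC\,\d\rho)\w\eta_1\w\cdots\w\eta_n$, with the
$\eta_j$ extended as $(1,0)$-forms. Thus $|h|^2\tau_\rho$ and
$\kappa_\rho$ are both universal constant multiples of the canonical
volume form $\theta\w(\d\theta)^n$. By~\eqref{eq: nu}, so is
$|h|^{2N/(N+1)}\nu$.
\end{remark}

\subsection{Two invariants}
Formula~\eqref{eq: AVR} defines $R(\Omega,h)$ for each
$h\not\equiv0$ that is holomorphic on~$\Omega$ and smooth on~$\Ob$.
It is unchanged when $h$ is multiplied by a nonzero constant.
An \emph{embedding} will mean a smooth embedding $F:\Ob\to\bbC^N$
that is holomorphic on~$\Omega$. By~\eqref{eq: nu},
\be\label{eq: invariance}
R\bigl(F(\Omega),h\bigr)=R\bigl(\Omega,(h\circ F)\det F'\bigr).
\ee

\begin{definition}
Let $I(\Omega)$ be the infimum of $R(\Omega,h)$ over all such~$h$, and let
$I^{\mathrm e}(\Omega)$ be the infimum of $R\bigl(F(\Omega),1\bigr)$
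over all embeddings~$F$.
\end{definition}

Thus $I\le I^{\mathrm e}$. Both are biholomorphic invariants, since
biholomorphisms between such domains extend smoothly to the
closures~\cite{Fef74}.

\section{The isoperimetric inequality}\label{sec: isop}

Let $K$ be the Bergman kernel of $\Omega$ with respect to~$v$. It is
smooth on $\Ob\times\Omega$ by Kerzman's theorem~\cite{Kerzman}.

\begin{theorem}[The isoperimetric inequality]\label{thm: isop}
For every $x\in\Omega$,
\be\label{eq: isop}
\int_M\bigl|K(\cdot,x)\bigr|^{\frac{2N}{N+1}}\,\d\nu
\ \le\ K(x,x)^{\frac{N}{N+1}},
\ee
that is, $R\bigl(\Omega,K(\cdot,x)\bigr)\le1$. If equality holds for
one~$x$, then $\Omega$ is biholomorphic to~$B$. In that case it holds
for all~$x$.
\end{theorem}

The last assertion follows from~\eqref{eq: invariance}, applied to a
biholomorphism $\Omega\to B$ that takes $x$ to~$0$. For the others,
assume that $x=0$ and set
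\be
h=K(\cdot,0)/K(0,0),\qquad V=\int_\Omega|h|^2\,\d v .
\ee
Then $h$ is the unique holomorphic function of least $L^2$-norm
with $h(0)=1$.

\subsection{The Green function}
Let $G$ be the pluricomplex Green function of~$\Omega$ with pole at~$0$.
It is plurisubharmonic and negative on~$\Omega$ and vanishes on~$M$.
Moreover $\E^{G}$ is continuous on~$\Ob$, and
\be\label{eq: pole}
\bigl|\,G-\log|z|\,\bigr|\le C,
\qquad
(\d\d^cG)^N=(2\pi)^N\delta_0\,;
\ee
see~\cite{Demailly}. By the work of B.~Guan~\cite{GuanB} and
B\l ocki~\cite{Blocki}, $G$ is locally $C^{1,1}$ on
$\Ob\setminus\{0\}$. Hopf's lemma gives $\d G\ne0$ on~$M$.
So $\kappa_G$ and $\tau_G$ are defined, and they have continuous,
positive densities.

\begin{proposition}[Total mass]\label{prop: mass}
$\kappa_G(M)=1$.
\end{proposition}

\begin{proof}
If $u=\lambda\rho$ is smooth on~$\Ob$, Stokes' theorem gives
\be\label{eq: stokes}
\int_\Omega(\d\d^cu)^N=(2\pi)^N\int_M\lambda^N\,\d\kappa_\rho\,.
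\ee
Both sides are continuous in the $W^{2,q}$-norm for $q>2N$.
Hence \eqref{eq: stokes} holds for every $u\in C^{1,1}(\Ob)$ that
vanishes on~$M$. Take $u=\chi(G)$, where $\chi$ is smooth, convex,
constant near~$-\infty$ and equal to the identity near~$0$. This
plurisubharmonic function agrees with~$G$ near~$M$, so its total
Monge--Amp\`ere mass is $(2\pi)^N$.
\end{proof}

For $t\le0$, set $\Omega_t=\{G<t\}$. If
$\gamma:[-\infty,0)\to[0,\infty)$ is continuous, convex and
nondecreasing, set
\be
\mu_\gamma(t)=\min\Bigl\{\,\int_{\Omega_t}|f|^2\,\E^{-\gamma(G-t)}\,\d v
\ \Bigm|\ f\text{ holomorphic on }\Omega_t,\ f(0)=1\Bigr\}.
\ee
In particular, $\mu_0(0)=V$. The next statement is known. Its proof is
the argument of Berndtsson and Lempert~\cite{BL}; see also~\cite{BZ}.

\begin{proposition}[Monotonicity]\label{prop: mono}
The function $\log\bigl(\E^{-2Nt}\mu_\gamma(t)\bigr)$ is concave and
nonincreasing on $(-\infty,0]$.
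\end{proposition}

\begin{proof}
Berndtsson's theorem~\cite[Theorem~1.1]{Bern06} states the following.
If $\phi$ is plurisubharmonic on a pseudoconvex domain
$\mathcal D\subset\bbC\times\bbC^N$, and $K_\zeta$ is the Bergman
kernel of the slice over~$\zeta$ with weight $\E^{-\phi(\zeta,\cdot)}$,
then $\log K_\zeta(z,z)$ is plurisubharmonic on~$\mathcal D$ (or
identically $-\infty$). Apply it to
\[
\mathcal D=\{\,(\zeta,z)\in\bbC\times\Omega\mid G(z)<\Re\zeta<0\,\},
\qquad
\phi=\gamma\bigl(G(z)-\Re\zeta\bigr).
\]
Since $K_\zeta(0,0)=1/\mu_\gamma(\Re\zeta)$, the function in question is
concave for $t<0$. By~\eqref{eq: pole}, $\Omega_{t-1}$ contains the ball
of radius $\E^{t-1-C}$ about~$0$, so the function is bounded below.
A concave function that is bounded below as $t\to-\infty$ is
nonincreasing. Finally, $\mu_\gamma(t)\le\mu_\gamma(0)$ by restriction,
and $\mu_\gamma(0)\le\liminf_{t\to0^-}\mu_\gamma(t)$ by the theorems of
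Montel and Fatou. So the function is continuous at~$0$.
\end{proof}

\subsection{Proof of the inequality}
By Proposition~\ref{prop: mono},
\be\label{eq: squeeze}
\int_{\Omega_t}|h|^2\,\d v\ \ge\ \mu_0(t)\ \ge\ \E^{2Nt}\,V,
\ee
with equality at $t=0$. Subtracting from~$V$, dividing by $2N|t|$ and
letting $t\to0^-$ gives
\be\label{eq: trace}
\int_M|h|^2\,\d\tau_G\le V.
\ee
(In one variable, this step is the basis of Q.~Guan's proof of Saitoh's
conjecture~\cite{GuanQ}.) Now \eqref{eq: nu}, H\"older's inequality and
Proposition~\ref{prop: mass} yield
\be\label{eq: holder}
\int_M|h|^{\frac{2N}{N+1}}\,\d\nu
\ \le\ \kappa_G(M)^{\frac1{N+1}}
      \Bigl(\int_M|h|^2\,\d\tau_G\Bigr)^{\frac N{N+1}}
\ \le\ V^{\frac N{N+1}},
\ee
which is~\eqref{eq: isop}.

\subsection{The case of equality}
Suppose now that $R(\Omega,h)=1$. Then equality holds
in~\eqref{eq: trace} and in H\"older's inequality, so
\be\label{eq: proportional}
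|h|^2\,\tau_G=V\,\kappa_G\,.
\ee
In particular $h$ has no zeros on~$M$. Its zero set is therefore a
compact complex hypersurface in~$\Omega$, which is empty since $N\ge2$.
Thus \emph{$h$ has no zeros on~$\Ob$.}

Equality in~\eqref{eq: trace}, together with~\eqref{eq: squeeze}, also
shows that $\log\bigl(\E^{-2Nt}\mu_0(t)\bigr)$ has left derivative zero
at $t=0$. Being concave and nonincreasing, it is constant:
\be\label{eq: linear}
\mu_0(t)=\E^{2Nt}\,V\qquad\text{for all }t\le0.
\ee

The rest of the proof has four steps. From now on,
\be
\gamma(s)=-2\log\bigl(1-\E^{2s}\bigr).
\ee
Note that $\gamma$, $\gamma'$ and $\gamma''$ are continuous functions of
$\E^{2s}\in[0,1)$, that $\gamma''(s)>0$ for finite~$s$, and that
$(\gamma')^2\E^{-\gamma}$ and $\gamma''\E^{-\gamma}$ are bounded.

\subsubsection{The extremal function does not depend on~$t$}
Statements of this kind occur in the work of Q.~Guan and
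Mi~\cite{GuanMi}. Here is a direct argument.

The function $g(\lambda,z)=G(\lambda z)-\log|\lambda|$ is
plurisubharmonic and differs from $\log|z|$ by at most~$C$. It
therefore extends plurisubharmonically across $\lambda=0$, and
$g(\lambda,cz)=g(c\lambda,z)+\log|c|$. Set $g_0=g(0,\cdot)$.
Then $D=\{g_0<0\}$ is a bounded domain that is \emph{balanced}, meaning
that $cD\subset D$ for $|c|\le1$. The set $\{g_0=0\}$ has measure zero.

Fix $z\ne0$. The mean of $g(\cdot,z)$ over $|\lambda|=r$ is at least
$g_0(z)$, while $\limsup_{\lambda\to0}g(\lambda,z)\le g_0(z)$. So the
mean of $|g(\cdot,z)-g_0(z)|$ over that circle tends to~$0$ with~$r$.
Integrating in~$z$ and using the rotation invariance of~$v$, one finds
that $g(r,\cdot)\to g_0$ in~$L^1_{\mathrm{loc}}$. The sets
$\E^{-t}\Omega_t=\{g(\E^t,\cdot)<0\}$ are uniformly bounded, so
\be\label{eq: volD}
\lim_{t\to-\infty}\E^{-2Nt}\,v(\Omega_t)=v(D).
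\ee

By the upper semicontinuity of~$g$, each compact subset of~$D$ lies in
$\E^{-t}\Omega_t$ for all sufficiently negative~$t$. Rescale the
minimizers for $\mu_0(t)$ to these sets and pass to a normal limit.
By~\eqref{eq: linear}, this gives a holomorphic $f$ on~$D$ with
$f(0)=1$ and $\int_D|f|^2\,\d v\le V$. Since $D$ is balanced, the mean
value inequality shows that
\be\label{eq: DleV}
v(D)\le V.
\ee

Let $\omega=\gamma'\E^{-\gamma}>0$, so that
$\E^{-\gamma(s)}=\int_s^0\omega$. For any~$f$, Fubini's theorem gives
\be\label{eq: fubini}
\int_{\Omega_t}|f|^2\E^{-\gamma(G-t)}\,\d v
=\int_{-\infty}^0\omega(s)\int_{\Omega_{t+s}}|f|^2\,\d v\ \d s.
\ee
Take $f=1$ and let $t\to-\infty$. Proposition~\ref{prop: mono},
\eqref{eq: volD}, \eqref{eq: DleV} and~\eqref{eq: linear} imply
\[
\mu_\gamma(0)\ \le\ v(D)\int_{-\infty}^0\omega(s)\,\E^{2Ns}\,\d s
\ \le\ \int_{-\infty}^0\omega(s)\,\mu_0(s)\,\d s .
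\]
Now apply \eqref{eq: fubini} with $t=0$ to the minimizer~$f$ for
$\mu_\gamma(0)$. Since $\int_{\Omega_s}|f|^2\,\d v\ge\mu_0(s)$, equality
must hold for almost every~$s$, and hence, by left continuity, for all
$s\le0$. The case $s=0$ shows that $f=h$.

Thus $h$ is the minimizer on every~$\Omega_t$. Consequently,
\be\label{eq: reproducing}
\int_{\Omega_t}f\,\bar h\,\d v=f(0)\,\E^{2Nt}\,V
\ee
for all $t<0$ and all holomorphic~$f$ on~$\Omega$.

\subsubsection{A holomorphic vector field}
Equation~\eqref{eq: reproducing} puts one in the case of equality in
H\"ormander's $L^2$-estimate. The idea of extracting a holomorphic vector
field from this situation by approximation is taken from
Berndtsson~\cite{Bern15}.

Set $\phi=\gamma(G)$ and $u=\bigl(\gamma'(G)-2N\bigr)h$. Integration by
parts gives
\[
\int_{-\infty}^0(\gamma'-2N)\,\E^{2Ns-\gamma}\,\d s=0,
\qquad
\int_{-\infty}^0\bigl((\gamma'-2N)^2-\gamma''\bigr)\,
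\E^{2Ns-\gamma}\,\d s=0 .
\]
By~\eqref{eq: reproducing}, $G$ pushes $f\bar h\,\d v$ forward to
$f(0)\,V\,\d(\E^{2Ns})$. Hence $u$ is orthogonal to the holomorphic
functions in $L^2(\Omega,\E^{-\phi})$, and
\be\label{eq: hormeq}
\int_\Omega|u|^2\E^{-\phi}\,\d v
=\int_\Omega\gamma''(G)\,|h|^2\E^{-\phi}\,\d v .
\ee
Call this common value~$E$.

Exhaust $\Omega$ by smooth, strictly pseudoconvex domains
$W_j\Subset\Omega$, and let $G_j$ be a mollification of~$G$ near
$\overline{W_j}$. By Dini's theorem, the mollifying radii can be taken
so small that $G_j<0$ and that $\gamma$, $\gamma'$, $\gamma''$ at $G_j$
differ from their values at $G$ by at most $1/j$ on~$\overline{W_j}$.
Also $G_j\to G$ in $C^1_{\mathrm{loc}}(\Omega\setminus\{0\})$. Set
\[
\phi_j=\gamma(G_j),\qquad
u_j=\bigl(\gamma'(G_j)-2N\bigr)h=f_j+u_j^\perp,
\]
where $f_j$ is holomorphic and $u_j^\perp$ is orthogonal to the
holomorphic functions in $L^2(W_j,\E^{-\phi_j})$. Norms and inner
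products will be taken in this space.

Extended by zero, the functions $u_j\E^{-\phi_j/2}$ converge to
$u\,\E^{-\phi/2}$ in $L^2(\Omega)$. The $f_j\E^{-\phi_j/2}$ are bounded in $L^2(\Omega)$, and
each of their weak limits has the form $f\E^{-\phi/2}$ with $f$
holomorphic. Therefore
$\|f_j\|^2=\langle u_j,f_j\rangle\to0$, and so $\|u_j^\perp\|^2\to E$.

By H\"ormander's theory~\cite[\S\S2.1--2.2]{Hormander}, one can write
$u_j^\perp=\bar\p^{\,*}\beta_j$, where
$\beta_j=\sum_kX_j^k\,\d\bar z^k$ is $\bar\p$-closed and lies in the
domain of the weighted adjoint. One has
$\|\beta_j\|\le C\|u_j^\perp\|$, with $C$ depending only on the
diameter of~$\Omega$, and the Morrey--Kohn--H\"ormander inequality reads
\be\label{eq: MKH}
\sum_{k,l}\Bigl\|\frac{\p X_j^k}{\p\bar z^l}\Bigr\|^2
+\int_{W_j}\sum_{k,l}(\phi_j)_{k\bar l}\,X_j^k\,\overline{X_j^l}\,
 \E^{-\phi_j}\,\d v\ \le\ \|u_j^\perp\|^2 .
\ee
Let $X_j=\sum_kX_j^k\,\p/\p z^k$. Because $G_j$ is plurisubharmonic, the
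Hermitian form in~\eqref{eq: MKH} is at least
$\gamma''(G_j)\,|X_jG_j|^2$. On the other hand,
\[
\|u_j^\perp\|^2=\langle\bar\p u_j,\beta_j\rangle
=\int_{W_j}\gamma''(G_j)\,h\,\overline{X_jG_j}\,\E^{-\phi_j}\,\d v .
\]
Expanding a square, one obtains
\begin{multline*}
\sum_{k,l}\Bigl\|\frac{\p X_j^k}{\p\bar z^l}\Bigr\|^2
+\int_{W_j}\gamma''(G_j)\,\bigl|X_jG_j-h\bigr|^2\,\E^{-\phi_j}\,\d v\\
\le\ \int_{W_j}\gamma''(G_j)\,|h|^2\,\E^{-\phi_j}\,\d v-\|u_j^\perp\|^2 .
\end{multline*}
By~\eqref{eq: hormeq}, the right side tends to $E-E=0$. A subsequence of
the~$X_j$ converges weakly in $L^2_{\mathrm{loc}}$, and its limit~$X$ is
therefore holomorphic and satisfies $XG=h$ away from~$0$. Since $h$
has no zeros, $Y=X/(2h)$ is a holomorphic vector field on~$\Omega$ with
\be\label{eq: YG}
YG={\textstyle\frac12}\qquad\text{on }\Omega\setminus\{0\}.
\ee

\subsubsection{Linearization}
Let $T_\zeta$ be the flow of~$Y$ in complex time. By~\eqref{eq: YG},
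\be\label{eq: flow}
G\bigl(T_\zeta(z)\bigr)=G(z)+\Re\zeta\qquad(z\ne0).
\ee
The sets $\{s\le G\le t\}$ with $-\infty<s\le t<0$ are compact, so $T_\zeta(z)$ is
defined whenever $\Re\zeta<-G(z)$. No other orbit reaches~$0$ in finite
time, so $Y(0)=0$. From \eqref{eq: pole} and~\eqref{eq: flow},
\be\label{eq: flowbound}
|T_\zeta(z)|\le\E^{2C+\Re\zeta}\,|z| .
\ee
If $L$ is the linear part of~$Y$ at~$0$, it follows that the entire
function $\E^{\zeta(L-1)}$ is bounded. Thus $L$ is the identity.

By~\eqref{eq: flowbound}, the $t$-derivative of $\E^{-t}T_t$ is now
$O(\E^t)$ as $t\to-\infty$, uniformly on~$\Omega$. So
$F=\lim_{t\to-\infty}\E^{-t}T_t$ is a bounded holomorphic map
on~$\Omega$ with $F'(0)=1$. As a nondegenerate limit of injective maps,
it is injective. It satisfies $F\circ T_\zeta=\E^\zeta F$.
Hence $\psi=\E^{2G}\circ F^{-1}$ extends to a plurisubharmonic function
on~$\bbC^N$ that is $C^1$ and positive away from~$0$, with
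\be
\psi(cz)=|c|^2\,\psi(z)
\qquad\text{and}\qquad
F(\Omega)=\{\psi<1\}.
\ee

Let $K'$ be the Bergman kernel of the balanced domain $F(\Omega)$.
Homogeneous polynomials of different degrees are orthogonal there.
So $K'(z,0)$ is constant, and the derivatives $\p K'(z,x)/\p\bar x^k$ at
$x=0$ form a basis of the linear functions of~$z$. The transformation
law of the Bergman kernel now shows that $\det F'=h$, and that each
component of $hF$ is a linear combination of $K(\cdot,x)$ and its first
$\bar x$-derivatives at $x=0$. Thus $F$ is smooth on~$\Ob$, with
nowhere-vanishing Jacobian.

It follows that $F$ immerses $M$ onto the $C^1$-hypersurface
$\{\psi=1\}$. That hypersurface is therefore smooth and, since it is
transverse to the rays from~$0$, the function $\psi$ is smooth away
from~$0$.

\subsubsection{The balanced domain is an ellipsoid}
Set $G'=\frac12\log\psi$. Since $\det F'=h$,
equation~\eqref{eq: proportional} says that $\tau_{G'}=V\kappa_{G'}$ on
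$\{\psi=1\}$. Away from~$0$ one has $(\d\d^cG')^N=0$, so
\[
(\d\d^c\psi)^N=2^{N+1}N\,\psi^N\,\d G'\w\d^cG'\w(\d\d^cG')^n .
\]
Thus $\det(\psi_{k\bar l})$ is a positive constant on $\{\psi=1\}$ and,
by homogeneity, on $\bbC^N\setminus\{0\}$. In particular
$(\psi_{k\bar l})$ is positive definite. Differentiating twice gives
\[
\sum_{k,l}\psi^{k\bar l}\Bigl(\sum_j\psi_{j\bar\jmath}\Bigr)_{k\bar l}
=\sum_{j,k,l,r,s}\psi^{k\bar s}\,\psi^{r\bar l}\,
  \psi_{k\bar lj}\,\psi_{r\bar s\bar\jmath}\ \ge0 .
\]
The function $\sum_j\psi_{j\bar\jmath}$ is homogeneous of degree zero, so
it attains its maximum. By the strong maximum principle it is constant.
Hence all $\psi_{k\bar lj}$ vanish, and
$\psi=\sum\psi_{k\bar l}\,z^k\bar z^l$ is a Hermitian form. So
$F(\Omega)$ is linearly equivalent to~$B$, and Theorem~\ref{thm: isop}
is proved.\qed

\begin{example}[Domains with a center]
If the average over $\Omega$ of each square-integrable holomorphic
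function is its value at~$0$, then $K(\cdot,0)$ is constant.
Theorem~\ref{thm: isop} then gives $R(\Omega,1)\le1$ for the standard
volume form. This applies whenever $0\in\Omega$ and $\Omega$ is invariant under
a linear circle action with positive weights. The case of equal
weights is the one treated in~\cite[\S3]{DL}.
\end{example}

\section{Holomorphic forms on the ball}\label{sec: ball}

In this section $N\ge1$. For $\alpha>N$, let $v_\alpha$ be the
probability measure on~$B$ proportional to
$(1-|z|^2)^{\alpha-N-1}\,v$. Let $H^p$ be the Hardy space of~$B$, with
$\|f\|_{H^p}^p=\int_S|f|^p\,\d\sigma$.

\begin{theorem}[The sharp Hardy--Littlewood inequality]\label{thm: HL}
Let $0<p<q<\infty$ and $\alpha=Nq/p$. Every $f\in H^p$ satisfies
\be\label{eq: HL}
\Bigl(\int_B|f|^q\,\d v_\alpha\Bigr)^{1/q}\le\|f\|_{H^p}\,.
\ee
Equality holds exactly when $f=c\,(1-\langle z,\xi\rangle)^{-2N/p}$ for some
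$c\in\bbC$ and $\xi\in B$.
\end{theorem}

The proof tests the second variation on the coordinate functions after
normalizing the center of mass. This device goes back to
Hersch~\cite{Hersch}, and Frank and Lieb~\cite{FL} used it for sharp
inequalities on the CR-sphere. The use of a subcritical problem, whose
extremals are automatically centered, follows Hang and Yang~\cite{HY}.

\subsection{M\"obius invariance}
The following facts are standard~\cite[Chapters 1, 2 and~4]{Zhu}. The
involutive automorphism $\varphi_\xi$ of~$B$ that exchanges $0$
and~$\xi$ satisfies
\be\label{eq: mobius}
1-|\varphi_\xi(z)|^2=|k_\xi(z)|\,\bigl(1-|z|^2\bigr),
\qquad\text{where}\quad
k_\xi(z)=\frac{1-|\xi|^2}{(1-\langle z,\xi\rangle)^2}\,.
\ee
The operator $U_\xi f=k_\xi^{N/p}\,(f\circ\varphi_\xi)$ is an isometry
of~$H^p$, and $\varphi_\xi$ carries the measure $|f|^q\,v_\alpha$ to
$|U_\xi f|^q\,v_\alpha$. If $\|f\|_{H^p}\le1$, then
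$|f(z)|^p\le(1-|z|^2)^{-N}$. For such~$f$, the nondecreasing function
\[
m(t)=\int_S\bigl|f(\sqrt t\,z)\bigr|^q\,\d\sigma(z),\qquad 0\le t<1,
\]
therefore satisfies
\be\label{eq: mbound}
m(t)\le(1-t)^{-N(q-p)/p}=(1-t)^{N-\alpha}.
\ee

For $\beta\ge\alpha$, let $\bbE_\beta$ denote the mean over $(0,1)$
with weight $t^{N-1}(1-t)^{\beta-N-1}$. Then
$\int_B|f|^q\,\d v_\beta=\bbE_\beta(m)$ and $\bbE_\beta(t)=N/\beta$.
Let $C_\beta$ be the supremum of $\bbE_\beta(m)$ over
$\|f\|_{H^p}\le1$.

\subsection{The second variation}

\begin{proposition}[Centered extremals]\label{prop: second}
Let $\beta\ge\alpha$. Suppose that $\|f\|_{H^p}=1$, that
$\bbE_\beta(m)=C_\beta<\infty$, and that
$\int_Bz\,|f|^q\,\d v_\beta=0$. Then
\be\label{eq: cov}
\bbE_\beta\Bigl(\bigl(t-\tfrac N\beta\bigr)\,m\Bigr)
\le\Bigl(\frac N\alpha-\frac N\beta\Bigr)\,C_\beta\,.
\ee
\end{proposition}

\begin{proof}
The smooth function of $c\in\bbC^N$ given by
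\[
\frac1q\log\int_B\bigl|f\,\E^{\langle z,c\rangle}\bigr|^q\,\d v_\beta
-\frac1p\log\int_S\bigl|f\,\E^{\langle z,c\rangle}\bigr|^p\,\d\sigma
\]
has a maximum at $c=0$. Its Laplacian there is
\[
\frac{q}{C_\beta}\int_B|z|^2\,|f|^q\,\d v_\beta
-p\,\Bigl(1-\Bigl|\int_Sz\,|f|^p\,\d\sigma\Bigr|^2\Bigr).
\]
This is at most zero, so
$\bbE_\beta(t\,m)\le(p/q)\,C_\beta=(N/\alpha)\,C_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: HL}]
First let $\beta>\alpha$. The unit ball of $H^p$ is compact for locally
uniform convergence. By~\eqref{eq: mbound} and dominated convergence,
$\bbE_\beta(m)$ is continuous on it. So $C_\beta$ is finite and is
attained by some~$f$ of norm one. By~\eqref{eq: mobius},
\[
\int_B|U_\xi f|^q\,\d v_\beta
=\int_B|k_\xi|^{\beta-\alpha}\,|f|^q\,\d v_\beta\,.
\]
This is largest at $\xi=0$. Differentiating in~$\xi$ gives
$\int_Bz\,|f|^q\,\d v_\beta=0$, so \eqref{eq: cov} holds.

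Fix $t_0\in(0,1)$ and write $m=m_1+m_2$, where
$m_1=\min\bigl(m,m(t_0)\bigr)$. Both summands are nondecreasing, and
$m_2$ vanishes on $(0,t_0)$. Let $d_\beta$ be the weighted mean of
$t-N/\beta$ over $(t_0,1)$. Chebyshev's inequality for monotone
functions, applied on $(0,1)$ and on $(t_0,1)$, gives
\[
\bbE_\beta\Bigl(\bigl(t-\tfrac N\beta\bigr)\,m_1\Bigr)\ge0,
\qquad
\bbE_\beta\Bigl(\bigl(t-\tfrac N\beta\bigr)\,m_2\Bigr)
\ge d_\beta\,\bbE_\beta(m_2).
\]
With \eqref{eq: mbound} and~\eqref{eq: cov}, this yields
\[
C_\beta\ \le\ (1-t_0)^{N-\alpha}
+\frac1{d_\beta}\Bigl(\frac N\alpha-\frac N\beta\Bigr)\,C_\beta\,.
\]
As $\beta\to\alpha^+$, one has $d_\beta\to d_\alpha>0$. Thus
$\limsup_{\beta\to\alpha^+}C_\beta\le(1-t_0)^{N-\alpha}$. Letting
$t_0\to0$ and applying Fatou's lemma proves~\eqref{eq: HL}.

The multiples of the functions $U_\xi1$ give equality. Conversely, let $f$ have norm one
and give equality. For fixed $z\in B$, one has
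$\varphi_\xi(z)\to\xi_0$ as $\xi\to\xi_0\in S$. So the map
$\xi\mapsto\int_B\varphi_\xi\,|f|^q\,\d v_\alpha$ extends continuously
to the closed ball and is the identity on~$S$. By Brouwer's theorem it
vanishes at some $\xi\in B$. Proposition~\ref{prop: second}, with
$\beta=\alpha$, now applies to $U_\xi f$. It says that the covariance of
$t$ with the corresponding nondecreasing function~$m$ is at most zero,
so $m$ is constant. The subharmonic function $|U_\xi f|^q$ is then
harmonic, which forces $U_\xi f$ to be constant. Hence $f$ is a multiple
of~$U_\xi1$.
\end{proof}

\section{The minimax theorem}\label{sec: minimax}

\subsection{Arbitrary holomorphic forms}

\begin{theorem}[Minimax characterization of the sphere]\label{thm: minimax}
Every $\Omega$ satisfies $I(\Omega)\le1$, with equality if and only if
$\Omega$ is biholomorphic to~$B$. In that case $R(\Omega,h)=1$ exactly
when $h$ is a constant multiple of the Jacobian of a biholomorphism
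$\Omega\to B$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm: isop} gives $I(\Omega)\le1$, strictly unless $\Omega$
is biholomorphic to~$B$. In Theorem~\ref{thm: HL}, take $p=2N/(N{+}1)$
and $q=2$, so that $v_\alpha=v$. It then says that $R(B,h)\ge1$, with
equality exactly for the multiples of $(1-\langle z,\xi\rangle)^{-N-1}$.
These are the multiples of the Jacobians of the automorphisms of~$B$.
\end{proof}

\subsection{Forms induced by embeddings}

\begin{theorem}[The minimax over embeddings]\label{thm: embeddings}
Every $\Omega$ satisfies $I^{\mathrm e}(\Omega)\le1=I^{\mathrm e}(B)$.
If $N\ge3$ and $M$ is not {\upshape CR}-flat, then
$I^{\mathrm e}(\Omega)<1$. In particular, if $N\ge3$ and $M$ is
simply-connected, then $I^{\mathrm e}(\Omega)=1$ if and only if $\Omega$
is biholomorphic to~$B$.
\end{theorem}

The proof concentrates the volume at a boundary point, as in Aubin's
treatment of the Yamabe problem~\cite{Aubin}. The additional difficulty
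is that this must be done with injective maps.

Use coordinates $(z,w)\in\bbC^n\times\bbC$ and set $y=\Im w$. Give $z$
weight~$1$ and $w$ weight~$2$. Let $O_k$ denote a smooth function of
$(z,y)$ whose Taylor series at~$0$ has no terms of weight below~$k$.

\subsubsection{A global normal form}

\begin{proposition}[Exposed normal form]\label{prop: exposed}
Let $x\in M$. After replacing $\Omega$ by its image under an embedding,
one can assume that $x=0$ and that
\begin{enumerate}
\item $w\ne0$ on $\Ob\setminus\{0\}$, and
\item near~$0$, the domain is $\{\Re w>\Phi(z,y)\}$ with
$\Phi=|z|^2+P(z)+O_5$,
\end{enumerate}
where $P$ is a real harmonic polynomial of bidegree $(2,2)$. For $n\ge2$
it represents the Chern--Moser curvature of~$M$ at~$x$.
\end{proposition}

\begin{proof}
By Diederich, Forn\ae ss and Wold~\cite[Theorem~1.1]{DFW}, some
embedding takes $\Ob$ into a closed ball and $x$ to its boundary. So
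assume that $x=0$ and $\Re w\ge|z|^2+|w|^2$ on~$\Ob$. Near~$0$, $M$ is
given by $\Re w=H(z)+\Re Q(z)+O_3$, with $H$ Hermitian and $Q$ a
holomorphic quadratic form. Then $H+\Re Q\ge|z|^2$, and rotating $z$
gives $H-|Q|\ge|z|^2$.

The first step removes~$Q$. Choose $C\ge1$ with $|Q|\le C|z|^2$, set
$b=1/(2C)$, and for small $\lambda>0$ consider
\[
(z,w)\mapsto\bigl(z,\ w-Q(z)\,\chi\bigr),
\qquad\chi=(1+w/\lambda)^{-b}.
\]
For fixed~$z$, the $w$-derivative of $Q\chi$ has modulus at most
$\frac12$ on the half-plane $\Re w\ge|z|^2$. So this map is an embedding
of~$\Ob$. On~$\Ob$ one has $|\chi|\le1$ and $|\arg\chi|\le\pi/4$, and
hence $|1-\chi|\le1$.

Suppose that $w=Q\chi$ at a point of $\Ob\setminus\{0\}$. Then $z\ne0$
and $|z|^2\le|w|\le C|z|^2$. If the point is near~$0$, then
\[
0\ \ge\ H+\Re\bigl(Q\,(1-\chi)\bigr)-C'|z|^3\ \ge\ |z|^2-C'|z|^3 .
\]
So $|z|\ge c$ for a constant $c>0$ independent of~$\lambda$. But then
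$|Q\chi|\le C|z|^2(\lambda/c^2)^b<|z|^2$ once $\lambda$ is small, which
is a contradiction. After a linear change of~$z$, the new domain
therefore satisfies~(1) and has $\Phi=|z|^2+O_3$.

Near~$0$, any such domain has $\Re w\ge\frac12|z|^2-\frac12|w|$.
Together with~(1), this gives, with new positive constants,
\be\label{eq: cone}
|z|^2\le C|w|
\qquad\text{and}\qquad
|\lambda+w|\ge c\,\bigl(\lambda+|w|\bigr)
\qquad\text{on }\Ob
\ee
for all small $\lambda>0$.

For the second step, Chern and Moser~\cite{CM} provide a polynomial map
$(z+f,\,w+g)$ that brings the germ of~$M$ to the form~(2). Here $f$ has
only terms of weights $2$ and~$3$, and $g$ has only terms of weights $3$
and~$4$. The map
\[
\Psi=(z+f\chi,\ w+g\chi),\qquad\text{now with }\chi=(1+w/\lambda)^{-2},
\]
differs from it by terms that change $\Phi$ only by~$O_5$. Use the
coordinates $(z/\sqrt\lambda,\,w/\lambda)$ in both source and target.
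By~\eqref{eq: cone}, $\Psi$ then differs from the identity by
$O(\sqrt\lambda)$ on a neighborhood of~$\Ob$ whose width is independent
of~$\lambda$. By Cauchy's estimates, $\Psi$ is an embedding of~$\Ob$ for
small~$\lambda$. Finally, \eqref{eq: cone} gives
\[
|g\chi|\le C|w|^{3/2}\,\lambda^2\,(\lambda+|w|)^{-2}
\le C\sqrt\lambda\,|w|,
\]
so property~(1) is preserved.
\end{proof}

\subsubsection{Expansion of the ratio}
Let $\Omega$ be as in Proposition~\ref{prop: exposed}. For small
$\delta>0$, the projective map
\be
F_\delta(z,w)=\frac{(2\delta z,\ \delta^2-w)}{\delta^2+w}
\ee
is an embedding of~$\Ob$, by~\eqref{eq: cone}. It takes
$\{\Re w>|z|^2\}$ onto~$B$. Let $\|P\|^2$ be the mean of $P^2$ over the
unit sphere of~$\bbC^n$.

\begin{proposition}[Concentration]\label{prop: expansion}
$R\bigl(F_\delta(\Omega),1\bigr)\to1$ as $\delta\to0$. If $n\ge2$, then
\be\label{eq: expansion}
\log R\bigl(F_\delta(\Omega),1\bigr)
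=-\frac{(n+1)(n+3)}{2(n-1)}\,\|P\|^2\,\delta^4+O(\delta^5).
\ee
\end{proposition}

\begin{proof}
By~\eqref{eq: invariance}, the ratio equals
$R\bigl(\Omega^\delta,(1+w)^{-N-1}\bigr)$, where
$\Omega^\delta=\{(z,w)\mid(\delta z,\delta^2w)\in\Omega\}$. Set
$r=(|z|^4+y^2)^{1/4}$ and
$\Phi^\delta=\delta^{-2}\Phi(\delta z,\delta^2y)$. The dilation from
$\Omega$ to $\Omega^\delta$ multiplies $\nu$ by $\delta^{-2N}$ and $v$
by $\delta^{-2N-2}$. So the part of $\Ob$ outside a fixed neighborhood
of~$0$ contributes $O(\delta^{2N})$ to $A$ and to~$V$. Up to such errors
and constant factors,
\be\label{eq: graphAV}
\begin{aligned}
A&=\int_{r<c/\delta}\mathcal L(\Phi^\delta)^{\frac1{N+1}}\,
   \bigl|1+\Phi^\delta+\iC y\bigr|^{-2N}\,\d z\,\d y,\\
V&=\int_{r<c/\delta}\ \int_{\Phi^\delta}^\infty
   |1+s+\iC y|^{-2N-2}\,\d s\,\d z\,\d y .
\end{aligned}
\ee
Here $c$ is small and $\mathcal L(\Phi)$ is the density of
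$\kappa_\rho$ for $\rho=\Phi-\Re w$. It is a polynomial in the first and
second derivatives of~$\Phi$, normalized to equal
$\det(\Phi_{j\bar k})$ when $\Phi$ is independent of~$y$. It satisfies
$\mathcal L(\Phi^\delta)(z,y)=\mathcal L(\Phi)(\delta z,\delta^2y)$.

Where $\delta r<c$, one has $\mathcal L(\Phi^\delta)\ge\frac12$ and
\[
|\p_\delta^k\Phi^\delta|\le C_k\,r^{k+2},\qquad
|\p_\delta^k\mathcal L(\Phi^\delta)|\le C_k\,r^k,\qquad
|1+\Phi^\delta+\iC y|\ge c'(1+r^2).
\]
So the $k$-th $\delta$-derivatives of the $(z,y)$-integrands
in~\eqref{eq: graphAV} are $O\bigl((1+r)^{k-4N}\bigr)$. The measure of
$\{r<s\}$ is proportional to $s^{2N}$, so this bound is integrable for
$k<2N$. The case $k=0$ gives $R\to R(B,1)=1$, by dominated convergence.

Now let $N\ge3$. The cases $k\le5$ allow one to expand under the
integral signs to order~$4$, with error $O(\delta^5)$. Extending the
resulting integrals to all $(z,y)$ costs $O(\delta^{2N})$. If $P_5$ and
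$P_6$ are the terms of weights $5$ and~$6$ in~$\Phi$, then
\[
\log R=\delta^2\ell(P)+\delta^3\ell(P_5)+\delta^4\ell(P_6)
+\delta^4\mathcal Q(P)+O(\delta^5).
\]
Here $\ell$ is the first variation of $\log R$ at $\Phi=|z|^2$, and
$\mathcal Q(P)$ is the coefficient of $t^2$ in $\log R$ for
$\Phi=|z|^2+tP$. Both are computed by expanding the integrands.

The sphere is a critical point of~$R$. Indeed, by unitary invariance,
the first variation there is a multiple of the mean normal displacement,
and by scale invariance the multiple is zero. So $\ell$ vanishes on
compactly supported functions. Cutting off a polynomial of weight at
most~$6$ at $r\sim s$ changes $\ell$ by $O(s^{4-2N})$. Hence $\ell$
vanishes on $P$, $P_5$ and~$P_6$.

For $\Phi=|z|^2+tP$, the integrations in $y$ and~$s$ can be carried out.
Up to constants, they give
\[
A=\int_{\bbC^n}\frac{\det(\Phi_{j\bar k})^{1/(n+2)}}{(1+\Phi)^{2n+1}}\,\d z,
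\qquad
V=\int_{\bbC^n}\frac{\d z}{(1+\Phi)^{2n+2}}\,.
\]
Since $P$ is harmonic, it has mean zero on spheres about~$0$, and
\[
\det(\Phi_{j\bar k})^{1/(n+2)}
=1-\frac{t^2}{2(n+2)}\sum_{j,k}|P_{j\bar k}|^2+O(t^3).
\]
Two integrations by parts show that
$\int\sum|P_{j\bar k}|^2\E^{-|z|^2}=4\int P^2\E^{-|z|^2}$. So the mean
of $\sum|P_{j\bar k}|^2$ over the unit sphere is
$4(n{+}2)(n{+}3)\|P\|^2$. Using
\[
\int_0^\infty s^{n+k-1}(1+s)^{-m}\,\d s
=\frac{\Gamma(n+k)\,\Gamma(m-n-k)}{\Gamma(m)}\,,
\]
one finds that the coefficients of $t^2$ in $\log A$ and $\log V$ are,
respectively,
\[
\Bigl(\frac{n+2}2-2\Bigr)\frac{(n+1)(n+3)}{n-1}\,\|P\|^2
\qquad\text{and}\qquad
\frac{(n+2)(n+3)}2\,\|P\|^2 .
\]
Subtracting $(n{+}1)/(n{+}2)$ times the second from the first
gives~\eqref{eq: expansion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: embeddings}]
Proposition~\ref{prop: expansion} gives $I^{\mathrm e}(\Omega)\le1$, and
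Theorem~\ref{thm: minimax} gives $I^{\mathrm e}(B)\ge I(B)=1$. If $N\ge3$
and $M$ is not CR-flat, then the Chern--Moser curvature is nonzero at
some~$x$~\cite{CM}, and \eqref{eq: expansion} gives
$I^{\mathrm e}(\Omega)<1$. If $M$ is CR-flat and simply-connected, its
developing map $M\to S$ is a covering, and hence a CR-diffeomorphism.
By the Hartogs--Bochner theorem, applied to this map and to its inverse,
$\Omega$ is biholomorphic to~$B$.
\end{proof}

\section{Generalizations}\label{sec: generalizations}

\subsection{Weighted Bergman spaces}
Since Theorem~\ref{thm: HL} holds in every dimension, it also compares
Bergman spaces with one another.

\begin{corollary}[Contractive inclusions]\label{cor: bergman}
Let $k>N\ge1$ be an integer and let $0<p<q<\infty$. Every holomorphic
$f\in L^p(B,v_k)$ satisfies
\[
\Bigl(\int_B|f|^q\,\d v_{kq/p}\Bigr)^{1/q}
\le\Bigl(\int_B|f|^p\,\d v_k\Bigr)^{1/p},
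\]
with equality exactly when $f=c\,(1-\langle z,\xi\rangle)^{-2k/p}$ for
some $c\in\bbC$ and $\xi\in B$.
\end{corollary}

\begin{proof}
The orthogonal projection $\bbC^k\to\bbC^N$ carries the measure $\sigma$
of~$\bbC^k$ to~$v_k$. For $\alpha>k$, it carries the measure $v_\alpha$
of~$\bbC^k$ to the measure $v_\alpha$ of~$\bbC^N$. Apply
Theorem~\ref{thm: HL} in~$\bbC^k$ to the pullback of~$f$.
\end{proof}

\begin{remark}[Wehrl entropy]
The spaces of holomorphic functions in $L^2(B,v_k)$, for integers $k>N$,
carry the scalar holomorphic discrete series of $\SU(N,1)$. For a unit
vector~$f$, set $u_f=|f|^2(1-|z|^2)^k$, which is at most~$1$. Let
$\varpi=(1-|z|^2)^{-N-1}\,v$ be the invariant measure. With $p=2$,
Corollary~\ref{cor: bergman} says that
$\int u_f^s\,\d\varpi\le\int u_1^s\,\d\varpi$ for $s>1$, while the two
sides agree at $s=1$. Taking the right derivative at $s=1$ gives
\[
-\int_Bu_f\log u_f\,\d\varpi\ \ge\ -\int_Bu_1\log u_1\,\d\varpi .
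\]
Thus coherent states minimize the Wehrl entropy. For $N=1$, this was
conjectured by Lieb and Solovej~\cite{LS} and proved by
Kulikov~\cite{Kulikov}.
\end{remark}

\subsection{Remaining questions}
If $\Omega$ is not biholomorphic to~$B$ and $K(\cdot,x)$ has no zeros
on~$\Ob$ for some~$x$, then Theorem~\ref{thm: isop} supplies a genuine
unimodular structure on~$\Ob$ with $R<1$. In general, by Hurwitz's
theorem, the zeros of the Bergman kernel cannot be removed by
approximation. For this reason the arguments above do not decide whether
$I^{\mathrm e}(\Omega)=1$ can hold for a domain other than the ball when
$N=2$, or when $M$ is CR-flat and not simply-connected.

It has also not been shown that the infimum $I(\Omega)$ is attained when
$\Omega$ is not the ball. The strict inequality in
Theorem~\ref{thm: minimax} is the condition under which, by analogy with
the Yamabe problem, one would expect this.

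\end{document}
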